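\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=2.8cm,right=2.8cm,top=2cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmin}{Theorem}
\newtheorem*{corin}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\Oo}{\mathcal O}\newcommand{\hh}{\mathcal H}
\newcommand{\Ss}{\mathcal S}\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}\newcommand{\YY}{\mathcal Y}
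\newcommand{\ZZ}{\mathcal Z}\newcommand{\UU}{\mathcal U}
\newcommand{\AAA}{\mathcal A}\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathbb W}\newcommand{\Sch}{\mathbb S}
\newcommand{\FF}{\mathfrak F}\newcommand{\RR}{\mathfrak R}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\frob}{Frob}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gal}{Gal}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sym}{Sym}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\fib}{fib}
\newcommand{\syn}{\mathrm{syn}}

\begin{document}
\title{On the Tate--Shafarevich group of Asai motives}
\author{Claude}
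\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Hilbert newform over a real quadratic field, of arbitrary level and of weights at least $2$ of the same parity, whose Asai motive is self-dual. We assume that $f$ has no complex multiplication and is not a twist of its conjugate. We prove that the Bloch--Kato Selmer group of the weight zero twist of this motive, with divisible coefficients, is zero at all but finitely many primes. In particular, the whole Tate--Shafarevich group is finite at both near-central points. We assume neither ordinarity nor the non-vanishing of any Asai--Flach class. The proof uses classes ramified at a single prime, built from supersingular curves, whose denominators are bounded once and for all.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $M$ be a motive over $\Q$ with coefficients in a number field $L$. For every finite place $\lambda$ of $L$, fix a stable lattice $T_\lambda$ in the realisation $M_\lambda$. Bloch and Kato \cite{BK} attach to these data a Tate--Shafarevich group
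\[
\Sha(M)=\bigoplus_\lambda H^1_f(\Q,M_\lambda/T_\lambda)\big/(\text{maximal divisible subgroup}).
\]
Each summand is finite. They conjecture that the whole sum is finite, and its order enters their formula for special values of $L$-functions. An Euler system bounds one summand at a time, in terms of the divisibility of its bottom class. At a non-critical point it is usually not known that this class is non-zero for even one $\lambda$, whereas finiteness of $\Sha(M)$ would require it to be indivisible for almost all $\lambda$. (Throughout, ``almost all'' means all but finitely many.)

This is the situation for Asai motives. Let $F$ be a real quadratic field, with conjugation $\sigma$ and quadratic character $\varepsilon$. Let $f$ be a cuspidal Hilbert newform over $F$ of weight $(k+2,k'+2)$, where $k,k'\geq0$ and $k\equiv k'$ mod $2$. Lei, Loeffler and Zerbes \cite{LLZ} constructed an Euler system for the four-dimensional Asai representation $V_f^{\mathrm{As}}$, and Grossi \cite{Gr} proved its norm relations at all good inert and split primes. The Selmer bounds it gives are conditional on the non-vanishing of the classes. For critical twists, and under hypotheses on $p$, this condition is related to $L$-values in \cite{GLZ}. In parallel weight there are no critical twists.

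We study the twist of weight zero,
\[
M=V_f^{\mathrm{As}}\big(1+\tfrac{k+k'}2\big),
\]
under the following assumptions on the unitary automorphic representation $\Pi$ generated by $f$.
\begin{itemize}
\item[(H1)] The central character of $\Pi$ is trivial on the id\`eles of $\Q$.
\item[(H2)] $\Pi$ has no complex multiplication, and $\Pi^\sigma$ is not a twist of $\Pi$.
\end{itemize}
The first makes $M$ self-dual and the second makes it irreducible. If $k=k'$, then $M(1)$ is the representation in which the Asai--Flach classes with $j=k$ live.

\begin{thmin}[Theorem \ref{main}]
Assume \emph{(H1)} and \emph{(H2)}. Then $H^1_f(\Q,M_\lambda/T_\lambda)=0$ for almost all $\lambda$.
\end{thmin}

\begin{corin}[Corollary \ref{corsha}]
The groups $\Sha(M)$ and $\Sha(M(1))$ are finite. For almost all $\lambda$ we have $H^1_f(\Q,M_\lambda)=0$, and $H^1_f(\Q,M_\lambda(1))$ has dimension $1$ if $k=k'$ and $0$ otherwise, as the Bloch--Kato conjecture predicts.
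\end{corin}

There is no condition on the level of $f$ or on the discriminant of $F$, and inert and non-ordinary primes are included. The result applies, for instance, to every non-CM elliptic curve over $F$ which is not a $\Q$-curve (Corollary \ref{corell}). We do not determine the finite set of exceptional $\lambda$, nor the order of $\Sha(M)$.

\subsection*{Strategy and organisation of the paper}
As in Flach's work on the symmetric square \cite{Fl92}, we annihilate the Selmer group by means of classes over $\Q$ which are ramified at only one prime. Write $a_\ell$ for the trace of $\frob_\ell$ on $M$. Most of the paper is devoted to the following statement.

\begin{thmin}[Theorem \ref{flach}, Flach classes]
There is an arithmetic progression of primes inert in $F$, with finitely many members removed, such that the following holds for almost all $\lambda$. For every $\ell$ in this set with $\lambda\nmid\ell(a_\ell^2-4)$, there is a class in $H^1(\Q,T_\lambda(1))$ which satisfies the Bloch--Kato condition away from $\ell$ and whose residue at $\ell$ is non-zero modulo $\lambda$.
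\end{thmin}

We view the Hilbert modular surface $X$ as the Shimura variety of a quadratic space of signature $(2,2)$. For a suitable binary form $\beta_0$, the special cycle of codimension two attached to $\ell\beta_0$ is a sum of supersingular curves in characteristic $\ell$. We need to trivialise it on the integral model, and this takes three steps.
\begin{itemize}
\item A Siegel modular form with the Hecke eigenvalues determined by $f$ has a Galois representation induced from $F$. Its Fourier coefficient at $\ell\beta_0$ is therefore zero.
\item We embed $X$ in a Shimura variety $X^\sharp$ of large dimension attached to a unimodular lattice. The first step shows that a multiple of our cycle is the restriction of a homologically trivial cycle on $X^\sharp$. Since the Betti cohomology of $X^\sharp$ is finitely generated, the multiple can be taken independent of $\ell$.
\item The variety $X^\sharp$ has good reduction even at the bad primes of $f$, and it has very little cohomology in low degree. For almost all $p$ this forces the restricted cycle to vanish in a cohomology theory which remembers the Bloch--Kato conditions.
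\end{itemize}

Several ingredients come from earlier work. Special cycles on integral models of Hilbert modular surfaces were introduced by Kudla and Rapoport \cite{KR}, and the intersection matrix of the supersingular curves was studied by Tian and Xiao \cite{TX}. Flach's method was applied on these surfaces, in the base change case which we exclude, by Langer \cite{La} and by Wang \cite{Wa}. Passing to a larger Shimura variety and dividing by theta series is the device used by Yuan, Zhang and Zhang \cite{YZZ}, and by Howard and Madapusi \cite{HM} in their proof of Kudla's modularity conjecture on integral models. Their results hold in rational Chow groups and for trivial coefficients. We need coefficients and control of denominators, and we use only the cohomological modularity theorem of Funke and Millson \cite{FM}.

In \S\ref{sec1} we attach quadratic spaces to $f$, and in \S\ref{sec2} we carry out the first step. The special cycles are defined in \S\ref{sec3}, where we also compute them at inert primes. The second and third steps occupy \S\ref{sec4} and \S\ref{sec5}. The main theorem is deduced in \S\ref{sec6}.

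\section{Hilbert cuspforms and quadratic spaces}\label{sec1}
This section fixes the objects attached to $f$ and collects the known facts that we use about them. We enlarge $L$ whenever convenient. We write $p$ for the prime below $\lambda$, and often drop $\lambda$ from the notation.

\subsection{Galois representations}
Let $\rho$ be the two-dimensional representation of $G_F$ attached to $f$, and let $\ad\rho$ be its trace zero adjoint. The representation $M$ is orthogonal of determinant $\varepsilon$, and its restriction to $G_F$ is a twist of $\rho\otimes\rho^\sigma$. Thus $\wedge^2M=\ad\rho\oplus\ad\rho^\sigma$ on $G_F$, and the elements outside $G_F$ exchange the two summands. At a good inert prime $\ell$, the eigenvalues of Frobenius are $1,-1,u,u^{-1}$, with $u+u^{-1}=a_\ell$.

Twisting $f$ by a finite order character which restricts to $\varepsilon$ on the id\`eles of $\Q$ preserves (H1) and (H2) and replaces $M$ by $M\otimes\varepsilon$. So the choice of sign in the tensor induction plays no role.

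\begin{lemma}[Large image]\label{image}
Let $E$ be a number field containing $F$.
\begin{enumerate}[(i)]
\item The image of $G_E$ in $\SO(M)$ is Zariski dense.
\item For almost all $\lambda$, the $G_E$-module $\bar M=T/\lambda T$ is absolutely irreducible, and we have $H^1(\gal(E(\bar M)/E),\bar M)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $f$ is not CM, $\ad\rho$ and $\ad\rho^\sigma$ have dense image in $\SO_3$. They are not isomorphic, by (H2). Goursat's lemma gives (i) for $F$, and hence for $E$ because $\SO(M)$ is connected.

For almost all $\lambda$ the image of $\bar\rho$ contains a conjugate of $\mathrm{SL}_2(\mathbb F_p)$ \cite[\S3]{Di}. So $\ad\bar\rho$ and $\ad\bar\rho^\sigma$ are absolutely irreducible on $G_E$ for almost all $\lambda$. By (i), $\ad\rho$ and $\ad\rho^\sigma$ have different traces at some prime of $E$, so their reductions are non-isomorphic for almost all $\lambda$. It follows that $\End_{G_E}(\bar M)$ consists of scalars. Guralnick's theorem \cite{Gu} says that a faithful representation of dimension at most $p-3$ of a finite group without non-trivial normal $p$-subgroups is semisimple and has trivial $H^1$. It applies to $\bar M$, since $\bar\rho$ and $\bar\rho^\sigma$ are irreducible, and (ii) follows.
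\end{proof}

\subsection{The definite space}
Put $a=(k+k')/2$, $b=|k-k'|/2$ and $m=a+b$. For a four-dimensional quadratic space $(U,Q)$, let $\Sch(U)\subset U^{\otimes m}$ be the space of traceless tensors of shape $(a,b)$. Over $\C$ it is $\sym^k\boxtimes\sym^{k}$ if $k=k'$, and $(\sym^k\boxtimes\sym^{k'})\oplus(\sym^{k'}\boxtimes\sym^{k})$ otherwise. For $x=(x_1,x_2)\in U^2$ and a word $w\in\{1,2\}^m$, we write
\[
Q(x)=\tfrac12\big((x_i,x_j)\big)_{i,j},\qquad x^w=x_{w(1)}\otimes\dots\otimes x_{w(m)},
\]
and we let $\bar x^w$ be the projection of $x^w$ to $\Sch(U)$.

Let $B$ be the quaternion algebra over $F$ ramified exactly at the two infinite places. It descends to $\Q$, so it is the even Clifford algebra of a positive definite rational space $U$. The group $\GSpin(U)$ consists of the elements of $B^\times$ of rational norm. By (H1), the Jacquet--Langlands transfer of $\Pi$ restricts to automorphic forms on $\SO(U)$.

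Let $S$ be a sufficiently large finite set of primes, containing $2$. For $v\notin S$, let $\hh_v$ be the spherical Hecke algebra of the full orthogonal group $\mathrm O(U_v)$, with coefficients in $L$. The form $f$ determines a character $\theta$ of $\hh=\bigotimes_{v\notin S}\hh_v$. Its Satake parameter is given by $\frob_v$ acting on $M$, up to sign when $v$ is inert. In particular, at an inert prime $\ell$ the Kneser neighbour operator $\mathrm{Kn}_\ell$ has eigenvalue $\pm\ell a_\ell$.

For a symmetric matrix $\beta$, a word $w$ and a Schwartz function $\phi\in\Ss(U(\A_f)^2)$, consider the $\Sch(U)$-valued automorphic form
\[
r_{\beta,w,\phi}(g)=\sum_{x\in U^2,\ Q(x)=\beta}\phi(g^{-1}x)\,\bar x^w,\qquad g\in\mathrm O(U)(\A_f).
\]

\begin{prop}\label{theta}
There are $\beta_0>0$, $w_0$ and a $\Z$-valued $\phi^0$ such that $r=r_{\beta_0,w_0,\phi^0}$ has non-zero projection to the $\theta$-eigenspace.
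\end{prop}
\begin{proof}
Let $\pi$ be an automorphic representation of $\mathrm O(U)(\A)$ lying over a constituent of the above restriction. It is tempered \cite{Bl}. Its partial standard $L$-function is an Asai $L$-function of $\Pi$, so it does not vanish at $s=1,2$ \cite{Sh}.

At each place, one of $\pi_v$ and $\pi_v\otimes\det$ has a non-zero theta lift to $\Sp_4$ \cite{SZ}. The spherical one does so at almost all places, and at infinity it is $\Sch(U)$ that does. At a good split prime where Frobenius has no eigenvalue $\pm1$, the two are isomorphic. So after twisting $\pi$ by an automorphic sign character, all local lifts are non-zero. By \cite[Theorem 1.1]{Tak}, these properties imply that the global lift is non-zero.

The lift contains a non-zero holomorphic form of weight $(a+2,b+2)$, whose Fourier coefficients are the pairings of a vector of $\pi$ with forms $r_{\beta,w,\phi}$. This weight is not singular, so some coefficient with $\beta>0$ is non-zero. By linearity we may take $\phi$ to be $\Z$-valued.
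\end{proof}

\subsection{The indefinite spaces}\label{indef}
Enlarge $S$ so that $\phi^0$ is spherical and $\beta_0$ is unimodular outside $S$. Choose a prime $\ell_0\notin S$ which is inert both in $F$ and in $\Q(\sqrt{-\det\beta_0})$. Write $U\langle\ell\rangle$ for $(U,\ell Q)$. Let $V$ be the space of signature $(2,2)$ with
\[
V_{\ell_0}\simeq U_{\ell_0},\qquad V_v\simeq U\langle\ell_0\rangle_v\quad(v\neq\ell_0,\infty).
\]
It exists because its Hasse invariants differ from those of $U\langle\ell_0\rangle$ at exactly two places. For $v\notin S$ we have $V_v\simeq U_v$, so $\hh$ is also a Hecke algebra of $\mathrm O(V)$. The even Clifford algebra of $V$ is $M_2(F)$. Hence $G=\GSpin(V)$ is the group of elements of $\GL_2(F)$ of rational determinant, denoted $G^*$ in \cite{LLZ,Gr}.

Let $\PP$ be the set of primes $\ell\equiv\ell_0$ mod $N_0$, where $N_0$ is a high power of $\prod_{v\in S}v$. We choose the power so that for $\ell\in\PP$ and $v\in S$, the number $\ell/\ell_0$ is the square of an element of $\Z_v^\times$ which fixes $\phi^0$. Every $\ell\in\PP$ is then inert in $F$, the form $\beta_0$ is anisotropic modulo $\ell$, and $U\langle\ell\rangle$ is the definite space which agrees with $V$ at all primes other than $\ell$. We will later remove finitely many primes from $\PP$.

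Let $\eta$ run through a finite set of representatives for $\mathrm O(U_S)/\SO(U_S)$. We let $\phi^\eta\in\Ss(V_S^2)$ be the transport of $\eta\cdot\phi^0_S$ along a fixed isometry $U\langle\ell_0\rangle_S\simeq V_S$. Choose an even lattice $P\subset V$, self-dual outside $S$ and so small that all the $\phi^\eta$ are functions on $\Delta^2$, where $\Delta=P^\vee/P$. Let $N_1$ be the level of $P$.

By \cite{Ni}, for $n\equiv2$ mod $8$ large enough, $P$ embeds primitively in an even unimodular lattice $P^\sharp$ of signature $(n,2)$. Put $V^\sharp=P^\sharp\otimes\Q$, and let $\Lambda\subset P^\sharp$ be the orthogonal complement of $P$. It is positive definite, and $P^\sharp$ identifies $\Lambda^\vee/\Lambda$ with $\Delta$. Let $K_v^\sharp\subset\GSpin(V^\sharp_v)$ be the hyperspecial subgroup defined by $P^\sharp$, and put $K_v=K_v^\sharp\cap G(\Q_v)$.

We write $j:X\to X^\sharp$ for the Shimura varieties of $G$ and $\GSpin(V^\sharp)$ at finite levels contained in these. We write $X_0$ for the orbifold of level $\prod_vK_v$. Let $A$ be the Kuga--Satake abelian scheme over $X^\sharp$, and put $\WW=\End(H^1(A))^{\otimes m}$. This local system has weight zero and contains $(V^\sharp)^{\otimes m}$. Over $X$ it contains $\Sch=\Sch(V)$ as a direct summand.

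\begin{prop}\label{coh}
The following statements hold with rational coefficients.
\begin{enumerate}[(i)]
\item For $n$ large, $H^1(X^\sharp,\WW)=H^3(X^\sharp,\WW)=0$ and $H^2(X^\sharp,\WW)(1)$ is of Hodge type $(0,0)$.
\item We have $H^1(X,\WW)=0$. A character of $\hh$ occurring in $H^*(X_0,\WW)$ or in the boundary cohomology either is non-tempered at every split prime, or comes from a Hilbert cuspform $f'$. In the second case it occurs only in $H^2(X_0,\WW)$, and the Galois constituents of its eigenspace in $H^2(1)$ are constituents of the weight zero Asai representation of $f'$.
\item The $\theta$-eigenspace of $H^2(X_0,\Sch)(1)$ is a direct sum of copies of $M$.
\end{enumerate}
\end{prop}
\begin{proof}
In degree less than $n/2$, the cohomology of $X^\sharp$ is its $L^2$-cohomology. By the classification of \cite{VZ}, only types $(i,i)$ occur in this range; see \cite{BLMM}. This gives (i). For (ii) and (iii) see \cite{Ha}, \cite{BL} and \cite{Ne}.
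\end{proof}

We fix such an $n$ and put $\kappa=(n+2)/2$.

\section{Siegel modular forms}\label{sec2}
\subsection{Nearly holomorphic forms}
Let $\NN_s$ be the space of nearly holomorphic Siegel modular forms of genus two, of weight $\mathrm{Std}^{\otimes m}\otimes\det^s$ and of degree at most $m$ in $\mathrm{Im}(\tau)^{-1}$; see \cite{Shi}. It is finite dimensional at each level. Such a form is determined by its \emph{holomorphic part}, that is, its constant term as a polynomial in $\mathrm{Im}(\tau)^{-1}$.

Let $q\notin S$ be a split prime. Adding the eigenvalue $1$ to Satake parameters identifies $\hh_q$ with the spherical Hecke algebra of $\Sp_4(\Q_q)$. Under this identification, the two algebras act in the same way on the vector $\phi_q^0=\ch(P_q^2)$ of the Weil representation $\Ss(V_q^2)$ \cite{Ra}.

\subsection{The auxiliary prime}
\begin{prop}\label{aux}
There are a split prime $q\notin S$ and elements $t,h\in\hh_q$, with $\theta(t)=\theta(h)=1$, such that:
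\begin{enumerate}[(a)]
\item $1$ is not an eigenvalue of $\frob_q$ on $M$;
\item for every $\ell\in\PP$, the Fourier coefficient at $\ell\beta_0$ vanishes on $t\cdot\NN_2(\Gamma(N_1))$;
\item $h$ kills $H^i(X_0,\WW)$ for $i\neq2$, as well as the boundary cohomology;
\item at some place $\lambda_0$ of $L$, the Galois representation $h\cdot H^2(X_0,\WW)(1)$ has no non-zero subrepresentation whose Hodge--Tate weights are all zero.
\end{enumerate}
\end{prop}
\begin{proof}
The cusp forms in $\NN_2(\Gamma(N_1))$ generate finitely many automorphic representations of $\GSp_4$. Each of them contains a holomorphic form. So each has a four-dimensional semisimple $\lambda_0$-adic Galois representation $R$, whose Frobenius polynomials are the spin Hecke polynomials \cite{Tay}, \cite[\S5]{Pi}. Let $\nu$ be its similitude character.

Consider the finite list formed by the representations $\nu^{-1}\wedge^2R$ and $M'\oplus1\oplus1$, where $M'$ runs through the Asai representations in Proposition \ref{coh}(ii). Let $\mathbf G$ be the identity component of the Zariski closure of the image of $G_\Q$ in the sum of all these and of $M$. For each member of the list, the locus in $\mathbf G$ where it has the same characteristic polynomial as $M\oplus1\oplus1$ is closed. By Chebotarev's theorem and Lemma \ref{image}(i), there is a split prime $q\equiv1$ mod $N_1$ which satisfies (a), and whose Frobenius lies in $\mathbf G$ and avoids those loci which are proper. Then a member of the list which matches $M\oplus1\oplus1$ at $q$ is isomorphic to it on an open subgroup of $G_\Q$.

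Let $t$ act on $\NN_2(\Gamma(N_1))$ as the projector onto the generalised eigenspace of $\theta|_{\hh_q}$. Let $h$ do the same on the cohomology and boundary cohomology of $X_0$. Then (c) follows from Proposition \ref{coh}(ii). So does (d), because $M$ is irreducible on every open subgroup and has non-zero Hodge--Tate weights.

We turn to (b). First, the image of $t$ consists of cusp forms. Indeed, a non-cuspidal nearly holomorphic form has a non-zero constant term along the Klingen parabolic. The $\GL_1$-exponents of this constant term are products of integral powers of the norm with Dirichlet characters modulo $N_1$. So $\frob_q$ would have an eigenvalue in $q^\Z$ on $M$, contrary to purity and (a).

Now let $R$ belong to a cuspidal representation which contributes to the image of $t$. On an open normal subgroup we have $\nu^{-1}\wedge^2R\simeq M\oplus1\oplus1$. The plane $1\oplus1$ contains a non-zero decomposable bivector. So on this subgroup $R=R'\oplus R''$, with $R'$ and $R''$ two-dimensional and $R'\otimes R''\simeq\nu M$. Hence $\{\ad R',\ad R''\}=\{\ad\rho,\ad\rho^\sigma\}$. Every element outside $G_F$ therefore exchanges $R'$ and $R''$ and has trace zero. It follows that the Hecke operator $T(\ell)$ of $\GSp_4$ kills the image of $t$ for all $\ell\in\PP$.

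Finally, let $W_\beta(g)$ be the ad\`elic Fourier coefficients of a form in this image, and take $g$ with $g_\ell=1$. The cosets in $T(\ell)$ have representatives in the Siegel parabolic with Levi part $\mathrm{diag}(C,\ell\,{}^tC^{-1})$, where $C$ and $\ell C^{-1}$ are integral. Such a coset contributes to the coefficient at $\beta_0$ only if $\ell^{-1}\,{}^tC\beta_0C$ is $\ell$-integral. Since $\beta_0$ is anisotropic modulo $\ell$, this forces $C\in\ell\GL_2(\Z_\ell)$. So $W_{\beta_0}(g\cdot\mathrm{diag}(\ell,\ell,1,1)_\ell)=0$ for all such $g$. Translating on the left by the rational matrix $\mathrm{diag}(\ell,\ell,1,1)^{-1}$, we get $W_{\ell\beta_0}(g)=0$ whenever $g_\ell=1$.
\end{proof}

From now on the levels of $X$ and $X^\sharp$ are $K_v$ and $K_v^\sharp$ at all $v\neq q$, and small pro-$q$ groups at $q$. We fix $e_\theta\in\hh$ which acts as the projector onto the $\theta$-eigenspace both on $H^2(X_0,\Sch)$ and on the automorphic forms for $\mathrm O(U)$ of the weight and level of $r$. We remove from $\PP$ the primes involved in $e_\theta$. We also fix a coefficient ring $\Oo=\Oo_L[1/N_2]$. Here $N_2$ is a multiple of $2q|\Delta|$ which clears the denominators of $t$, of $h$ and of formula \eqref{proj} below.

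\section{Definition of the special cycles}\label{sec3}
\subsection{Integral models}\label{models}
The variety $X^\sharp$ has a smooth model $\XX^\sharp$ over $\Z[1/q]$, to which $A$ and the tautological line bundle $\omega$ extend \cite{Ki,KM}. We use the following facts from \cite[\S\S5,7]{MP16} and \cite[\S4]{AGHM}.
\begin{itemize}
\item For a connected $\XX^\sharp$-scheme $Y$ there is a module $V(A_Y)\subset\End(A_Y)[1/q]$ of special endomorphisms, on which $Q(x)=x\circ x$ is positive definite. For $v$ invertible on $Y$, the $v$-adic realisation embeds it isometrically in $V_v^\sharp$. In particular $x$ has a realisation $x_q\in V^\sharp_q$, defined up to the level group.
\item A special endomorphism lifts to a nilpotent divided power thickening exactly when its crystalline realisation is orthogonal to the lifted Hodge line. So the locus to which $x\neq0$ deforms is a Cartier divisor with normal bundle $\omega^{-1}$.
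\item Let $\XX$ be the normalisation of $\XX^\sharp$ in $X$. Then $\Lambda\subset V(A_\XX)$. Away from $S$, the scheme $\XX$ is the smooth canonical model of $X$, and its own special endomorphisms are those orthogonal to $\Lambda$.
\end{itemize}

By a \emph{model} of $X$ we mean a regular scheme $\YY$ with a proper birational map to $\XX$ which is an isomorphism over the regular locus. Models exist by \cite{CP}. The group $G(\Q_q)$ acts on the \'etale tower of the schemes $\XX$, and any finite set of translates of models is dominated by a model at a deeper level.

Over each $\Z_{(v)}$ with $v\neq q$ we have the toroidal compactifications of \cite[Theorems 1 and 2]{MP19}. That of $\XX^\sharp$ is smooth and projective, and its boundary is a relative normal crossings divisor. That of $\XX$ is toric along the boundary, over localisations of rings of integers. So near the boundary it is smooth over these rings, with relative normal crossings. In particular it also compactifies every model $\YY$.

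Put $\AAA=(A\times A^\vee)^m$, an abelian scheme over $\XX^\sharp$, and let $\BB$ be its pull-back to $\YY$. For an endomorphism $x$ of $A$, let $[x]$ be the class of the pull-back of the Poincar\'e bundle by $x\times1$. It is additive in $x$, and it realises to $x\in\End(H^1(A))$. We set $c=m+2$. Chow groups have coefficients in $\Oo$, and we use intersections with pseudo-divisors as in \cite[Chapters 2, 6 and 20]{Fu}.

\subsection{The cycles and their restriction}
Fix a positive semidefinite $\beta$ and a compact open subset of $(V_q^\sharp)^2$. Cut the subset into boxes $B_1\times B_2$, where each $B_i$ is a coset of $q^NP_q^\sharp$ with $N$ large, and work at a level which stabilises all the boxes. Two special endomorphisms of norm $\beta_{ii}$ with realisations in $B_i$ are equal, since their difference is divisible by $q^N$ and has bounded norm. So if $\beta_{ii}>0$, the locus where such an endomorphism $x_i$ exists is an effective Cartier divisor $\ZZ_i\subset\XX^\sharp$. If $\beta_{ii}=0$, we let $\ZZ_i$ be the pseudo-divisor $\omega^{-1}$, with $x_i=0$, when $0\in B_i$, and the empty divisor otherwise. By the same reasoning, $(x_1,x_2)$ takes at most one value on $\ZZ_1\cap\ZZ_2$.

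\begin{defi}\label{defcycle}
We put
\[
Z^\sharp(\beta,w,\ch(B_1\times B_2))=\prod_{i=1}^m\mathrm{pr}_i^*[x_{w(i)}]\cap\big(\ZZ_1\cdot\ZZ_2\cdot[\AAA]\big)\in\CH^c(\AAA)
\]
if $Q(x_1,x_2)=\beta$ on $\ZZ_1\cap\ZZ_2$, and we let this class be zero otherwise. We extend by linearity to $\phi\in\Ss((V_q^\sharp)^2,\Oo)$.
\end{defi}

This is compatible with subdividing the boxes. The covers involved have $q$-power degree, so $Z^\sharp(\beta,w,\phi)$ descends to any level which fixes $\phi$.

There is a parallel definition on a model $\YY$. A special endomorphism over a $\YY$-scheme decomposes as $x=x'+y$, with $y\in\Lambda^\vee[1/q]$ and $x'$ orthogonal to $\Lambda$. The class of $y$ in $\Delta$ depends only on $x'$, and we call it the type of $x'$. A non-zero $x'$ does not exist at a generic point of $\YY$, so it again defines a Cartier divisor. Using the $x'$ in place of the $x$, we get classes
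\[
Z(\beta,w,\phi)\in\CH^c(\BB),\qquad\phi\in\Oo[\Delta^2]\otimes\Ss(V_q^2,\Oo),
\]
where the basis vector $e_\mu$, for $\mu\in\Delta^2$, prescribes the types. These classes are compatible with changes of model and with the action of $G(\Q_q)$. This group acts on $\BB$ through $q$-power isogenies, and we normalise the pull-backs by powers of $q$ so that they respect the classes $[x]$.

\begin{defi}
Let $\FF^\sharp$ be the direct sum, over all $\beta\geq0$ and all $w$, of copies of $\Ss((V_q^\sharp)^2,\Oo)$. Let $\FF$ be the corresponding sum of copies of $\Oo[\Delta^2]\otimes\Ss(V_q^2,\Oo)$. We write their elements as sums of symbols $[\beta,w,\phi]$. For $\phi\in\Ss(V_q^2)$ and $\psi\in\Ss((\Lambda\otimes\Q_q)^2)$, we define
\[
\res[\beta,w,\phi\otimes\psi]=\sum_{y\in\Lambda^\vee[1/q]^2,\ Q(y)\leq\beta}\psi(y)\,[\beta-Q(y),w,e_y\otimes\phi].
\]
\end{defi}

We regard $Z^\sharp$ and $Z$ as linear maps on $\FF^\sharp$ and $\FF$. If $y_1,y_2,\dots\in\Lambda$ is an orthogonal basis of $\Lambda\otimes\Q$, then
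\begin{equation}\label{proj}
x'=x-\sum_i\Big(\frac x2+\frac{y_ixy_i}{2Q(y_i)}\Big).
\end{equation}
So there is a combination of pull-backs by isogenies of $A\times A^\vee$ over $\YY$ which takes $[x]$ to $[x']$. Let $\varpi$ be the operator on $\BB$ obtained by applying it to each of the $m$ factors.

\begin{lemma}[Restriction formula]\label{pull}
We have $\varpi\circ j^*\circ Z^\sharp=Z\circ\res$.
\end{lemma}
\begin{proof}
It is enough to treat one small box. Its projection to $(\Lambda\otimes\Q_q)^2$ contains at most one $y\in\Lambda^\vee[1/q]^2$ with $Q(y_i)\leq\beta_{ii}$. If there is none, both sides are zero. Otherwise the pseudo-divisor $j^*\ZZ_i$ is the one defined by $x_i'=x_i-y_i$. This is clear when $Q(y_i)<\beta_{ii}$. When $Q(y_i)=\beta_{ii}$ we have $x_i'=0$, and the claim is the description of the normal bundle. Finally, $Q(x)=Q(x')+Q(y)$, and $\varpi$ replaces $[x_i]$ by $[x_i']$.
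\end{proof}

\subsection{The cycles at an inert prime}
Fix $\ell\in\PP$. We recall the structure of the supersingular locus of $\XX_{\bar{\mathbb F}_\ell}$ from \cite[\S4]{KR}, \cite[\S\S5--7]{HP} and \cite{TX}. Every point which is not ordinary is supersingular. Put $V'=U\langle\ell\rangle$. The formal completion along the supersingular locus is
\[
\GSpin(V')(\Q)\big\backslash\ \mathrm{RZ}\times G(\A_f^\ell)/K^\ell .
\]
Each connected component of $\mathrm{RZ}_{\mathrm{red}}$ is a tree of projective lines $C_N$, indexed by the lattices $N\subset V'_\ell$ which are self-dual for the form of $U$. The lattice of special endomorphisms at a general point of $C_N$ is $N$. The curves $C_N$ and $C_{N'}$ meet, transversally and at one point, exactly when $N$ and $N'$ are Kneser neighbours. The self-intersection of $C_N$ in the special fibre is $-2\ell$.

\begin{lemma}[Multiplicity one]\label{mult}
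Let $x=(x_1,x_2)$ be orthogonal to $\Lambda$, with $Q(x)=\ell\beta_0$. Then the divisors of $x_1$ and $x_2$ meet only in the supersingular locus in characteristic $\ell$. Their intersection cycle is the sum of the $C_N$ with $x\in N^2$, each taken once.
\end{lemma}
\begin{proof}
The space $V_\ell$ is the sum of $\beta_0$ and a hyperbolic plane. If it represented $\ell\beta_0$, the complement would be hyperbolic, and we would get $\ell\beta_0\simeq\beta_0$. This is false, because $\ell\beta_0$ takes only values of odd valuation. So $x$ exists only in characteristic $\ell$. At an ordinary point, the special endomorphisms lie in a unimodular binary $\Z_\ell$-lattice, which is excluded for the same reason. Hence the intersection is proper and is supported on the stated curves.

We now compute the multiplicity along $C_N$. Let $W=W(\bar{\mathbb F}_\ell)$, and give $\Omega=N/\ell N$ the form $Q/\ell$. The $x_i$ span an anisotropic plane $\Omega_1\subset\Omega$, and its complement $\Omega_2$ is hyperbolic. At a point of $C_N$, the crystalline realisation of $V$ is a self-dual lattice $\mathbf L$ with $N_W\subset\mathbf L\subset\ell^{-1}N_W$. The Lagrangian $\LL=\ell\mathbf L/\ell N_W$ runs through one ruling of $\Omega\otimes\bar{\mathbb F}_\ell$. Let $\LL'$ be its inverse image under Frobenius. The Hodge line is $(\LL+\LL')/\LL\subset N_W/\ell\mathbf L$.

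Suppose that both $x_i$ lie on the Hodge line. Then the isotropic line $\LL\cap\LL'$ lies in $\Omega_2\otimes\bar{\mathbb F}_\ell$, which happens at finitely many points. So at a general point, the special fibre of the intersection has a tangent space of dimension at most one.

Suppose that the intersection has a point over $W/\ell^2$. The lifted Hodge line is generated by some $e\in N_W$ with $Q(e)\equiv(e,x_i)\equiv0$ mod $\ell^2$. Its image $\bar e$ lies in $\LL+\LL'$ but not in $\LL$, and it is isotropic, so $\bar e\in\LL'$. It also lies in $\Omega_2\otimes\bar{\mathbb F}_\ell$, whose two isotropic lines are stable under Frobenius. Hence $\bar e\in\LL$, a contradiction.

These two facts show that the cotangent space of the intersection has dimension at most one at a general point of $C_N$. The intersection is therefore reduced there.
\end{proof}

Let $t'\in\hh_q$ satisfy $\theta(t')=1$. By the lemma, $Z(\ell\beta_0,w_0,\phi^\eta\otimes t'\phi_q^0)$ is given by a cycle on the fibre of $\BB$ at $\ell$. For $p\neq\ell$, let $z_\ell^\eta$ be the component of its class in $H^2(\XX_{\bar{\mathbb F}_\ell},\Sch(1))=H^2(X_{\bar\Q},\Sch(1))$.

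\begin{prop}\label{prim}
For almost all $\lambda$ the following holds. For every $\ell\in\PP$ with $\lambda\nmid\ell(a_\ell^2-4)$, there is an $\eta$ such that $e_\theta z_\ell^\eta$ is not divisible by $\lambda$.
\end{prop}
\begin{proof}
By Proposition \ref{theta}, we can fix $g_0\in\mathrm O(U)(\A_f)$ and $u_0\in\Sch(U)$ with $c_0=((e_\theta r)(g_0),u_0)\neq0$.

The uniformisation includes an isometry $V'(\A_f^\ell)\simeq V(\A_f^\ell)$. Use it to transport $\phi^\eta$, together with the spherical functions outside $S$, and complete the result by a spherical function at $\ell$. By the choice of $\PP$, we obtain $\gamma\cdot\phi^0$ for some $\gamma\in\mathrm O(U)(\A_f)$. We choose $\eta$ so that $\det\gamma_v=\det g_{0,v}$ for all $v\in S$.

Each $g\in\SO(U)(\A_f)$ determines supersingular curves, and we let $C_g$ be one of them. On $C_g$ the sheaf $\Sch$ is constant with fibre $\Sch(V')$. By Lemma \ref{mult}, the class $e_\theta z_\ell^\eta$ is represented by the cycle whose coefficient along $C_g$ is $(e_\theta r)(g\gamma)$. Here we use that Hecke operators away from $\ell$ act through the second factor of the uniformisation. Its intersection number with the compact cycle $(C_g,u_0)$ is
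\[
\ell^m\big(((\mathrm{Kn}_\ell-2\ell)e_\theta r)(g\gamma),u_0\big)=\ell^{m+1}(\pm a_\ell-2)\,\big((e_\theta r)(g\gamma),u_0\big).
\]
We can choose $g$ so that $g\gamma$ and $g_0$ differ only by elements of the maximal compact subgroups of $\mathrm O(U_v)$ for $v\notin S$. The last factor is then $c_0$. The cycle $(C_g,u_0)$ and the operators $e_\theta,t'$ are integral, and $c_0$ is a unit, outside a finite set of places which does not depend on $\ell$.
\end{proof}

\section{Towards Flach classes}\label{sec4}
The arguments of this section take place over $\C$. Let $\RR\subset\FF^\sharp$ be the kernel of the map
\[
\FF^\sharp\longrightarrow\varinjlim H^4\big(X^\sharp(\C),(V^\sharp)^{\otimes m}\big)\otimes L
\]
which sends a symbol to the Betti class of the corresponding cycle $Z^\sharp$. The limit is over the level at $q$.

\subsection{Division by theta series}
For $\mu\in\Delta^2$, choose $y_\mu\in(\Lambda^\vee)^2$ in the class $\mu$, and put $\psi_\mu=\ch(y_\mu+q^N\Lambda_q^2)$. For $N$ large, every other $y\in\Lambda^\vee[1/q]^2$ in the support of $\psi_\mu$ satisfies $\tr Q(y)\geq\tr Q(y_\mu)+1$. Hence
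\begin{equation}\label{tri}
[\beta,w,e_\mu\otimes\phi]=\res[\beta+Q(y_\mu),w,\phi\otimes\psi_\mu]-\sum[\beta',w,e_{\mu'}\otimes\phi],
\end{equation}
where the sum is finite and $\tr\beta'\leq\tr\beta-1$ in every term.

\begin{prop}\label{modular}
Let $\alpha:\FF\to\C$ be an $\Oo$-linear map which vanishes on $\res(\RR)$. Then
\[
\alpha[\ell\beta_0,w_0,\phi^\eta\otimes t\phi_q^0]=0\quad\text{for all $\ell\in\PP$ and all $\eta$.}
\]
\end{prop}
\begin{proof}
Write $\mathbf q^\beta=e^{2\pi i\tr(\beta\tau)}$, and consider the formal series
\[
\Theta(\phi)=\sum_\beta\big(\alpha[\beta,w,\phi]\big)_w\mathbf q^\beta,\qquad\Theta^\sharp(\phi^\sharp)=\sum_\beta\big(\alpha\res[\beta,w,\phi^\sharp]\big)_w\mathbf q^\beta.
\]
By assumption, $\alpha\circ\res$ is induced by a linear form on the cohomology of the tower $X^\sharp$.

We recall \cite[Theorem 1.1]{FM}. Equip the special cycles with the traceless parts of the tensors $x^w$, and multiply the degenerate ones by powers of the Euler class $c_1(\omega^{-1})$. Then their generating series is the cohomology class of a theta series. In particular it is a holomorphic Siegel modular form, and it depends equivariantly on the Schwartz function. Our cycles agree with these in the degenerate case, by the description of the normal bundle. The full tensor $x^w$ is a combination of traceless tensors, with coefficients polynomial in $Q(x)$. Multiplying the coefficient of $\mathbf q^\beta$ by an entry of $\beta$ is a derivative in $\tau$, which is the holomorphic part of a Maass--Shimura operator. Hence $\Theta^\sharp(\phi^\sharp)$ is the holomorphic part of a form $\Phi^\sharp(\phi^\sharp)\in\NN_\kappa$, and $\Phi^\sharp$ is equivariant for $\Sp_4(\Z[1/q])$.

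Let $\vartheta_\mu(\psi)=\sum_{y\in\mu}\psi(y)\mathbf q^{Q(y)}$, a theta series of weight $\kappa-2$. The definition of $\res$ gives
\begin{equation}\label{system}
\sum_{\mu\in\Delta^2}\Theta(e_\mu\otimes\phi)\,\vartheta_\mu(\psi)=\Theta^\sharp(\phi\otimes\psi)\qquad\text{for all }\psi.
\end{equation}
At any given $\tau$, the value $\vartheta_{\mu'}(\psi_\mu)$ tends to $\delta_{\mu\mu'}\mathbf q^{Q(y_\mu)}$ as $N\to\infty$. So the vectors $(\vartheta_\mu(\psi))_\mu$ span $\C^{\Delta^2}$ at every point.

Now consider the linear system $\sum_\mu\Phi_\mu\vartheta_\mu(\psi)=\Phi^\sharp(\phi\otimes\psi)$, in unknown functions $\Phi_\mu$. The determinants which express its consistency are nearly holomorphic modular forms. Their holomorphic parts vanish by \eqref{system}, so they vanish. The system therefore has a unique solution $\Phi_\mu=\Phi(e_\mu\otimes\phi)$, which is nearly holomorphic everywhere. By uniqueness, $\Phi$ is equivariant for the Weil representation of $\Sp_4(\Z[1/q])$ on $\C[\Delta^2]\otimes\Ss(V_q^2)$, and so takes values in $\NN_2$. By Koecher's principle and induction using \eqref{tri}, the holomorphic part of $\Phi(\phi)$ is $\Theta(\phi)$.

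The form $\Phi(\phi^\eta\otimes\phi_q^0)$ has level $\Gamma(N_1)$, and $\Phi(\phi^\eta\otimes t\phi_q^0)=t\cdot\Phi(\phi^\eta\otimes\phi_q^0)$. We conclude by Proposition \ref{aux}(b).
\end{proof}

\subsection{Bounded denominators}
\begin{prop}\label{bounded}
There are an integer $N_3\geq1$ and a level for $X^\sharp$ with the following property. For all $\ell\in\PP$ and all $\eta$, there is an element $\mathfrak a\in\RR$ of this level such that
\[
\res(\mathfrak a)=N_3\cdot[\ell\beta_0,w_0,\phi^\eta\otimes t\phi_q^0].
\]
\end{prop}
\begin{proof}
Let $\FF_0\subset\FF^\sharp$ be spanned by the symbols $[\beta,w_0,t\phi_q^0\otimes\psi_\mu]$, for all $\beta$ and $\mu$. By induction using \eqref{tri}, $\res(\FF_0)$ contains all the symbols $[\beta,w_0,\phi^\eta\otimes t\phi_q^0]$.

Only finitely many Schwartz functions occur in $\FF_0$, so its cycles live at a single level. Their classes come from the cohomology at this level with coefficients in $(P^\sharp)^{\otimes m}\otimes\Oo$, which is a finitely generated $\Oo$-module. So $\FF_0/(\FF_0\cap\RR)$ is finitely generated.

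Let $\FF_1$ be the set of elements of $\FF_0$ whose restriction lies in $\res(\RR)$. It contains $\FF_0\cap\RR$. Hence the torsion submodule of $\FF_0/\FF_1$ is killed by some integer $N_3\geq1$. By Proposition \ref{modular}, the symbols in the statement are torsion in $\FF/\res(\RR)$. Their multiples by $N_3$ therefore lie in $\res(\FF_1)$.

The module $\FF_1/(\FF_0\cap\RR)$ is also finitely generated. So $\res(\FF_1)$ is spanned by $\res(\FF_0\cap\RR)$ and the restrictions of finitely many further elements of $\RR$. All of these have a common level.
\end{proof}

\section{Definition of the Flach classes}\label{sec5}
\subsection{Syntomic and \'etale cohomology}
We first recall the input from $p$-adic Hodge theory. Let $\UU$ be a regular scheme, flat and of finite type over $\Z[1/q]$, and let $p>c+1$ be different from $q$. Suppose that $\UU_{\Z_{(p)}}$ is the complement of a relative strict normal crossings divisor in a smooth projective scheme. The rational syntomic complex of this pair over $\Z_p$, with logarithmic poles along the divisor, is
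\[
R\Gamma_\syn(\UU)=\fib\big(1-p^{-c}\varphi:\ \mathrm{Fil}^cR\Gamma_{\mathrm{dR}}(\UU_{\Q_p})\to R\Gamma_{\mathrm{dR}}(\UU_{\Q_p})\big).
\]
It has a period map to $R\Gamma(\UU_{\Q_p},\Q_p(c))$, which is compatible with the Hochschild--Serre spectral sequence. Writing $H^i=H^i(\UU_{\bar\Q_p},\Q_p(c))$, this map identifies the natural filtration of $H^i_\syn$ with an exact sequence
\begin{equation}\label{synseq}
0\to H^1_f(\Q_p,H^{i-1})\to H^i_\syn(\UU)\to H^0(\Q_p,H^i)\to0.
\end{equation}
This is the good reduction form of \cite[Theorem A and \S4]{NN}. We define
\begin{align*}
C_!(\UU)&=\fib\big(R\Gamma(\UU[1/p],\Z_p(c))\to R\Gamma(\UU_{\Q_p},\Q_p(c))\big),\\
C(\UU)&=\fib\big(R\Gamma(\UU[1/p],\Z_p(c))\oplus R\Gamma_\syn(\UU)\to R\Gamma(\UU_{\Q_p},\Q_p(c))\big),
\end{align*}
so that there is an exact triangle $C_!(\UU)\to C(\UU)\to R\Gamma_\syn(\UU)$.

\begin{prop}\label{cycleclass}
There is a cycle class map from codimension $c$ cycles on $\UU$, modulo rational equivalence, to $H^{2c}(C(\UU))$. It commutes with pull-back by morphisms which extend to the compactifications. On cycles supported in a fibre of characteristic $\ell\neq p$, it is given by the \'etale class with supports.
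\end{prop}
\begin{proof}
Glue $\UU$ to its compactification over a neighbourhood of $p$. We obtain a regular scheme $\bar\UU$ and a normal crossings divisor $D$ with complement $\UU$. Sato \cite{Sa07,Sa13} defines $p$-adic \'etale Tate twists $\mathfrak T(c)_{\bar\UU}$ and $\mathfrak T(c)_{(\bar\UU,D)}$, which are contravariant for morphisms of pairs and equal to $\Z_p(c)$ on $\UU[1/p]$.

The first of these receives Chern classes and cycle classes. Since $(c-1)!$ is invertible, the cycle class is a unit multiple of a Chern class, so it commutes with pull-back. By the Gysin triangle of \cite[\S3]{Sa13}, cycles on the components of $D$ have trivial class in the cohomology of $\mathfrak T(c)_{(\bar\UU,D)}$. So this class depends only on the restriction of the cycle to $\UU$.

Along the fibre at $p$, the complex $\mathfrak T(c)_{(\bar\UU,D)}$ is by definition the fibre of the residue map from the truncated nearby cycles to the logarithmic Hodge--Witt sheaf. As $p>c+1$, this fibre is the syntomic complex of the pair, by \cite[Theorem 5.1]{Ts} and \cite[\S3]{EN}. Restricting to $\UU[1/p]$ and to $\bar\UU_{\Z_p}$, we get a map $R\Gamma(\bar\UU,\mathfrak T(c)_{(\bar\UU,D)})\to C(\UU)$.
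\end{proof}

We will use only finitely many schemes and morphisms, chosen independently of $p$ and $\ell$. By resolving singularities over $\Q$ and spreading out, they have compatible compactifications of the above kind for almost all $p$. Replacing a compactification by one which dominates it does not change $C(\UU)$. So for almost all $p$, all our morphisms act on these complexes. We extend coefficients to $\Oo_{L,\lambda}$ without further mention.

Consider the endomorphism of $\AAA$ or $\BB$ which multiplies the $2m$ factors by $2m$ distinct primes. We indicate by a superscript $\circ$ the generalised eigenspace on which it acts by the product of these primes. For $p$ large, the $\circ$-part of the \'etale cohomology in degree $i+2m$, with coefficients $\Z_p(c)$, is the cohomology of the base in degree $i$, with coefficients $\WW(2)$. The classes of all our cycles lie in the $\circ$-part.

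\subsection{Vanishing of the restricted cycles}
We fix the level of Proposition \ref{bounded}. At this level, $h$ acts as a finite linear combination of elements of $G(\Q_q)$. So on a suitable model $\YY$ of deeper level, the operator $J=h\circ\varpi\circ j^*$ is a finite linear combination of pull-backs by morphisms $\BB\to\AAA$.

\begin{prop}\label{key}
For almost all $\lambda$ and every $\mathfrak a\in\RR$ of the fixed level, the class of $Z(h\cdot\res\mathfrak a)$ in $H^{2c}(C(\BB))$ is zero.
\end{prop}
\begin{proof}
By Lemma \ref{pull}, this class is the image under $J$ of the class $\xi\in H^{2c}(C(\AAA))^\circ$ of $Z^\sharp(\mathfrak a)$. By \eqref{synseq} and Proposition \ref{coh}(i), the group $H^{2c}_\syn(\AAA)^\circ$ injects into geometric cohomology. The geometric class of $\xi$ is zero, since $\mathfrak a\in\RR$. Hence $\xi$ comes from $H^{2c}(C_!(\AAA))^\circ$. We show that $J$ kills this whole group.

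For a constructible sheaf $\mathcal G$ on $\Z[1/pq]$, let $H^i_!(\mathcal G)$ be the cohomology of the fibre of
\[
R\Gamma(\Z[1/pq],\mathcal G)\to R\Gamma(\Q_p,\mathcal G\otimes\Q).
\]
Both sides have cohomological dimension two. So $H^4_!(\mathcal G)=0$, and $H^3_!(\mathcal G)=0$ if the generic stalk of $\mathcal G$ is finite. Moreover $H^2_!(\mathcal G)=0$ if $\mathcal G$ is supported at finitely many closed points.

Let $\mathcal G^i_\sharp$ and $\mathcal G^i$ be the higher direct images of $\WW(2)$ from $\XX^\sharp[1/p]$ and from $\YY[1/p]$. The groups $H^{2c}(C_!)^\circ$ are the abutments, in total degree $4$, of spectral sequences with terms $H^{i'}_!(\mathcal G^i_\sharp)$ and $H^{i'}_!(\mathcal G^i)$.

The sheaves $\mathcal G^i_\sharp$ are lisse on the whole of $\Z[1/pq]$, because $\XX^\sharp$ has smooth compactifications with relative normal crossings boundary at every prime of this ring. For almost all $p$ they are torsion-free. Then $\mathcal G_\sharp^1=\mathcal G^3_\sharp=0$ by Proposition \ref{coh}(i), and $H^0_!(\mathcal G^4_\sharp)=0$ by definition. So on $\XX^\sharp$ only the term $H^2_!(\mathcal G^2_\sharp)$ contributes. On $\YY$ the deeper terms $H^3_!(\mathcal G^1)$ and $H^4_!(\mathcal G^0)$ vanish, by Proposition \ref{coh}(ii). It is therefore enough to show that $J:H^2_!(\mathcal G^2_\sharp)\to H^2_!(\mathcal G^2)$ is zero.

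By Proposition \ref{coh}(i), the Hodge--Tate weights of $H^2(X^\sharp,\WW)(1)$ are all zero. By Proposition \ref{aux}(d), the map $J:H^2(X^\sharp,\WW)\to H^2(X,\WW)$ is zero at $\lambda_0$. It is then zero on rational Betti cohomology, and hence integrally for almost all $\lambda$. So the image of $\mathcal G^2_\sharp\to\mathcal G^2$ is supported at finitely many closed points, and its $H^2_!$ vanishes.
\end{proof}

\subsection{The classes in Galois cohomology}
For $\ell\in\PP$ different from $p$, let $\partial_\ell:H^1(\Q,T(1))\to H^1(I_\ell,T(1))^{\frob_\ell}=T^{\frob_\ell}$ be the residue map. As usual, $H^1_f(\Q_v,T(1))$ is the inverse image of $H^1_f(\Q_v,M(1))$.

\begin{thm}[Flach classes]\label{flach}
For almost all $\lambda$ the following holds. For every $\ell\in\PP$ with $\lambda\nmid\ell(a_\ell^2-4)$, there is a class $c_\ell\in H^1(\Q,T(1))$ such that
\begin{enumerate}[(i)]
\item $c_\ell\in H^1_f(\Q_v,T(1))$ for every prime $v\neq\ell$;
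\item $\partial_\ell(c_\ell)\notin\lambda T$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose $\eta$ as in Proposition \ref{prim}, for $t'=h^2t$. By Propositions \ref{bounded} and \ref{key}, the vertical cycle $N_3\cdot Z(\ell\beta_0,w_0,\phi^\eta\otimes ht\phi_q^0)$ has trivial class in $H^{2c}(C(\BB))$. By the localisation sequence, its class with supports is the boundary of an element of $H^{2c-1}(C(\BB[1/\ell]))^\circ$. Let
\[
\zeta\in H^3(\YY[1/p\ell],\WW(2))
\]
be the \'etale component of this element. We apply $h$ once more, passing to a fixed model $\YY'$ of deeper level. By Proposition \ref{aux}(c), the geometric class of $h\zeta$ is zero for almost all $\lambda$. So the Hochschild--Serre spectral sequence sends $h\zeta$ to a class in $H^1(\Q,H^2(X_{\bar\Q},\WW(2)))$.

Project the coefficients to $\Sch$ and apply $e_\theta$. We obtain a class in $H^1(\Q,H(1))$, where $H=e_\theta H^2(X_0,\Sch)(1)$, and its residue at $\ell$ is $\pm N_3e_\theta z_\ell^\eta$. By Proposition \ref{coh}(iii) and Lemma \ref{image}(ii), $H$ is a direct sum of copies of $T$ for almost all $\lambda$. By Proposition \ref{prim}, one of the components satisfies (ii). We call it $c_\ell$, and check (i) at each place.

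\underline{$v=q$}. By purity and Proposition \ref{aux}(a), we have $H^1(\Q_q,M(1))=0$.

\underline{$v=p$}. The class $h\zeta$ comes from syntomic cohomology and is geometrically trivial. The claim follows from \eqref{synseq}.

\underline{$v\neq p,q,\ell$}. We work with rational coefficients over the strict henselisation $O$ of $\Z$ at $v$. The compactification of $\YY'$ from \S\ref{models} and proper base change give an exact sequence
\[
H^3_c(\YY'_{\bar{\mathbb F}_v},\WW(2))\to H^3(\YY'_O,\WW(2))\to H^3_\partial(\YY'_O,\WW(2)).
\]
The boundary has relative normal crossings, in a neighbourhood which is smooth over finite extensions of $O$. So the last group injects into the boundary cohomology of $X_{\bar\Q}$. By Proposition \ref{aux}(c), the class $h\zeta$ comes from the first group. This group has weights at most $3-4=-1$, by Deligne's theorem. Since $h\zeta$ is fixed by Frobenius, it is zero in $H^3(\YY'_O,\WW(2))$. Hence the image of $c_\ell$ in $H^1(\Q_v,M(1))$ is unramified.

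All the places $\lambda$ discarded in this argument depend only on the data fixed before the choice of $\ell$.
\end{proof}

\section{Selmer and Tate--Shafarevich groups}\label{sec6}
\subsection{Vanishing of the Selmer group}
\begin{thm}\label{main}
Assume \emph{(H1)} and \emph{(H2)}. Then $H^1_f(\Q,M_\lambda/T_\lambda)=0$ for almost all $\lambda$.
\end{thm}
\begin{proof}
Put $E=\Q(\mu_{N_0})$, a field which contains $F$. By Lemma \ref{image}(i), there is $\ell_1\in\PP$ with $a_{\ell_1}^2\neq4$. Let $\tau\in G_\Q$ be a Frobenius element at $\ell_1$. We consider the places $\lambda\nmid2\ell_1(a_{\ell_1}^2-4)[E:\Q]$ for which Lemma \ref{image}(ii) and Theorem \ref{flach} hold. For these, $T$ is unique up to scaling and self-dual. Moreover $1$ is a simple eigenvalue of $\tau$ on $\bar M$, and we let $\bar e$ be an eigenvector.

Suppose that the Selmer group is non-zero. It then contains a non-zero element killed by $\lambda$, which comes from a non-zero class $s\in H^1(\Q,\bar M)$. Let $\Gamma$ be the absolute Galois group of $E(\bar M)$. By Lemma \ref{image}(ii) and the inflation--restriction sequence, the homomorphism $s:\Gamma\to\bar M$ is non-zero.

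Let $\gamma\in\Gamma$. By Chebotarev's theorem, there is a prime $\ell\neq p$ in $\PP$, unramified in the extension of $E(\bar M)$ cut out by $s$, whose Frobenius in this extension is $\tau\gamma$. Then $a_\ell\equiv a_{\ell_1}$ mod $\lambda$, so the class $c_\ell$ is defined. Its residue reduces to a non-zero multiple of $\bar e$.

The Bloch--Kato conditions for $T(1)$ and $M/T$ are orthogonal under local duality \cite[Proposition 3.8]{BK}. The reciprocity law for $c_\ell\cup s$ therefore has only one term, the one at $\ell$, and it reads
\[
(\bar e,s(\tau\gamma))=0.
\]
Now $s(\tau\gamma)=s(\tau)+\tau s(\gamma)$, and $\tau$ fixes $\bar e$. Comparing with $\gamma=1$, we find $(\bar e,s(\gamma))=0$ for all $\gamma\in\Gamma$. So $s(\Gamma)$ spans a non-zero proper $G_\Q$-stable subspace of $\bar M$. This contradicts irreducibility.
\end{proof}

\begin{cor}\label{corsha}
The groups $\Sha(M)$ and $\Sha(M(1))$ are finite. For almost all $\lambda$ we have
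\[
H^1_f(\Q,M_\lambda)=0,\qquad\dim H^1_f(\Q,M_\lambda(1))=\begin{cases}1&\text{if }k=k',\\0&\text{otherwise.}\end{cases}
\]
\end{cor}
\begin{proof}
Each summand of $\Sha(M)$ is finite, and almost all of them are zero by the theorem. The group $\Sha(M(1))$, formed with the dual lattices, is dual to $\Sha(M)$ by \cite{Fl90}. The theorem also gives $H^1_f(\Q,M_\lambda)=0$. Poitou--Tate duality then yields
\[
\dim H^1_f(\Q,M_\lambda(1))=\dim(M_{\mathrm{dR}}/\mathrm{Fil}^1)-\dim M(1)^+ .
\]
Here $\dim M(1)^+=2$, and the Hodge filtration of $M$ jumps at $\pm(a+1)$ and $\pm b$. The formula follows.
\end{proof}

These dimensions are the orders of vanishing of $L(M,s)$ at $s=1$ and at $s=0$.

\begin{cor}\label{corell}
Let $\mathcal E$ be an elliptic curve over $F$, without complex multiplication and not geometrically isogenous to $\mathcal E^\sigma$. Then $H^1_f(F,\Hom(T_p\mathcal E^\sigma,\mathcal E[p^\infty]))=0$ for almost all $p$.
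\end{cor}
\begin{proof}
The curve is modular \cite{FLS}, and its newform satisfies (H1) and (H2). The induction of $\Hom(V_p\mathcal E^\sigma,V_p\mathcal E)$ to $G_\Q$ is $M\oplus(M\otimes\varepsilon)$. We apply Shapiro's lemma, and then the theorem to both summands.
\end{proof}

\subsection{A remark on the Asai--Flach Euler system}
For $k=k'$, Corollary \ref{corsha} shows that $H^1_f(\Q,M_\lambda(1))$ is a line for almost all $\lambda$. One expects this line to be spanned by the Asai--Flach class of \cite{LLZ,Gr} with $j=k$, for suitable local data. Our argument does not use that class, and it does not prove that the class is non-zero. It also does not cover the degenerate case $F=\Q\oplus\Q$ of Rankin--Selberg convolutions, where there are no inert primes.

\end{document}
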